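\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Co}{\mathbb{C}}
\newcommand{\Op}{\mathcal{O}}
\newcommand{\Lo}{\mathcal{L}}
\newcommand{\Bo}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Multipliers and complemented von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a von Neumann algebra which is a complemented subspace of
$B(H)$ is injective. More generally, if there is a bounded linear
projection from a $C^*$-algebra onto a subalgebra which has a predual,
then there is a conditional expectation onto that subalgebra. This
removes the hypothesis of complete boundedness from a theorem of
Christensen and Sinclair, and of Pisier. As in the theory of multipliers
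of dual operator spaces, the method is to replace a module property by
an inequality for columns, which survives weak* limits. We also show
that a $C^*$-algebra whose Banach--Mazur distance to some dual Banach
space is less than $2$ is a von Neumann algebra, and that $2$ is best
possible here.
\end{abstract}

\maketitle

\section{Introduction.}

Two classical theorems extract algebraic information about a
$C^*$-algebra from its norm. Tomiyama's theorem \cite{To} says that a
projection of norm $1$ onto a $C^*$-subalgebra is a conditional
expectation. Sakai's theorem \cite{Sa} says that a $C^*$-algebra which
is isometric to a dual Banach space is a von Neumann algebra. Both have
isometric hypotheses. This paper is concerned with what remains of them
when the maps involved are merely bounded.

A von Neumann algebra $N \subset B(H)$ is {\em injective} if it is the
range of a projection of norm $1$ on $B(H)$. Since the work of Connes
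\cite{Co} this has been recognized as the right notion of amenability
for von Neumann algebras. It is an old problem whether the words `of
norm $1$' may be replaced by `bounded'; see \cite{CS1,CW}. Christensen
and Sinclair \cite{CS1} showed that they may if $N$ is properly
infinite, so that the problem concerns algebras of type II$_1$. Among
these, the answer is known for factors which contain a free group factor
(Haagerup and Pisier \cite{HP}), for factors with property $\Gamma$
(Christensen \cite{Ch}), and for factors with nontrivial fundamental
group (Christensen and Wang \cite{CW}). To our knowledge the general case
has remained open. Our main result settles it, with any $C^*$-algebra in
place of $B(H)$.

\begin{theorem} \label{main}
Let $B$ be a $C^*$-algebra, and let $N$ be a $C^*$-subalgebra of $B$
which has a predual. If there is a bounded linear projection of $B$ onto
$N$, then there is a conditional expectation of $B$ onto $N$. In
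particular, a von Neumann algebra on $H$ is injective if and only if it
is a complemented subspace of $B(H)$.
\end{theorem}

We make three remarks. First, nothing is assumed about weak*-continuity
of the projection, or about the size of its norm. Second, the predual is
needed. The sequences with limit $0$ along a fixed free ultrafilter form
a complemented subalgebra of $\ell^\infty$. This subalgebra has no
identity, so it is not the range of a conditional expectation.

Third, Theorem \ref{main} sharpens the following result. It is due to
Christensen and Sinclair \cite{CS2}, and to Pisier \cite{P1} when $N$ is
semifinite. For $M = B(H)$ see \cite{CS1,P2}.

\begin{theorem} \label{cb} {\rm (Christensen--Sinclair, Pisier)}
Let $N$ be a von Neumann subalgebra of a von Neumann algebra $M$. If
there is a completely bounded projection of $M$ onto $N$, then there is
a projection of norm $1$ of $M$ onto $N$.
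\end{theorem}

We use Theorem \ref{cb} only for the properly infinite summand of $N$.
Our treatment of the II$_1$ case does not produce a completely bounded
map until the last step, where the expectation itself appears.

The plan of that treatment resembles an argument in Blecher's paper \cite{B}. By
\cite{BEZ}, a map $T$ on an operator space is a left multiplier of
multiplier norm at most $1$ exactly when
$$ \left[ \begin{array}{c} x \\ y \end{array} \right] \mapsto
\left[ \begin{array}{c} Tx \\ y \end{array} \right] $$
is completely contractive. The key step in \cite{B} is that such a
column inequality is preserved by pointwise weak* limits of maps. One may
therefore exchange an algebraic property for an inequality, take a limit,
and then recover algebra from the inequality. In \cite{B} this yields a
nonselfadjoint version of Sakai's theorem.

The criterion of \cite{BEZ} is itself of no use for a map which is only
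bounded, but the same three steps can be carried out with a different
inequality. We measure columns by the operator norm in the domain, and
by the trace in the range. If a projection $P$ commutes with
multiplication by a copy of $M_n$ in $N$, then it satisfies a column
inequality of this kind, and also a row inequality, with an error of
order $1/n$. In the weak* limit the errors vanish. The two exact
inequalities together produce a conditional expectation.

Several ingredients have been used before. Sinclair and Smith \cite{SS}
applied Grothendieck's inequality to matrix units in order to estimate
module maps on a II$_1$ factor. The link between injectivity and the
splitting of operators into a row part and a column part is due to
Haagerup and Pisier \cite{HP}. In \cite{P1} Pisier obtains an expectation
from a projection which is bounded on rows and on columns in the
operator norm. The use of hypertraces and of the Powers--St{\o}rmer
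inequality goes back to \cite{Co}. What we add is that every bounded
projection can be averaged so as to satisfy the weaker, tracial,
inequalities, and that these suffice.

Passing an inequality to a weak* limit also gives an isomorphic form of
Sakai's theorem.

\begin{theorem} \label{sak}
Let $A$ be a $C^*$-algebra, $Y$ a Banach space, and
$T : A \rightarrow Y^*$ a linear isomorphism with
$\Vert T \Vert \Vert T^{-1} \Vert < 2$. Then $A$ is $*$-isomorphic to a
von Neumann algebra, and $Y$ is isomorphic to the predual of $A$. The
first conclusion can fail if $\Vert T \Vert \Vert T^{-1} \Vert = 2$.
\end{theorem}

The closest earlier results that we know are the following. Amir
\cite{Am}, and Isbell and Semadeni \cite{IS}, proved that $K$ is Stonean
if $C(K)$ has projection constant less than $2$. Ricard and Roydor
\cite{RR} studied almost completely isometric maps between
$C^*$-algebras. In Theorem \ref{sak} the space $Y^*$ is not assumed to
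have any algebraic or matricial structure.

In \S 2 we treat algebras of type II$_1$. In \S 3 we finish the proof of
Theorem \ref{main}, and give applications to the weak expectation
property and to ternary rings of operators. Theorem \ref{sak} is proved
in \S 4, which is independent of \S 2 and \S 3.

We close the introduction with notation and some standard facts. A
projection {\em onto} a subspace is an idempotent linear map with that
range. For a linear map $P$ we write $P^{(k)}$ for the induced map on
$k \times k$ matrices. A bounded map from a Banach space $X$ into a dual
space has a unique weak*-continuous extension to $X^{**}$, with the same
norm. For a von Neumann algebra $N$, the extension of the identity map is
a normal $*$-homomorphism $\kappa : N^{**} \rightarrow N$. Thus there is a
central projection $r \in N^{**}$ such that $y \mapsto ry$ is a
$*$-isomorphism of $N$ onto $rN^{**}$, and $\kappa(ry) = y$.

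The first fact is the noncommutative little Grothendieck inequality
\cite[Theorem A.1]{H2}.

\begin{lemma} \label{gro}
If $S$ is a bounded linear map from a $C^*$-algebra $M$ into a Hilbert
space, then there are states $f, g$ on $M$ with
$$ \Vert S(x) \Vert^2 \leq \Vert S \Vert^2 \,
\big( f(x^*x) + g(xx^*) \big), \qquad x \in M . $$
\end{lemma}

The second concerns the standard form of a von Neumann algebra $R$, with
conjugation $J$ \cite{H1}. Every normal positive functional $\varphi$ on
$R$ is the vector functional of a unique vector $\xi_\varphi$ in the
natural cone.

\begin{lemma} \label{ps}
Let $\varphi, \psi$ be normal positive functionals on $R$.
\begin{itemize}
\item [(1)] The map $u \mapsto uJuJ$ is a unitary representation of the
unitary group of $R$, and $uJuJ \xi_\varphi$ is the vector of the cone
which represents $\varphi(u^* \cdot u)$.
\item [(2)] If $e$ is the support of $(\psi - \varphi)_+$, then
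$\varphi(e) + \psi(1-e) \leq \langle \xi_\varphi , \xi_\psi \rangle$.
\end{itemize}
\end{lemma}

\begin{proof}
For (1) see \cite{H1}. The left side in (2) equals
$$ \Vert \psi \Vert - \Vert (\psi - \varphi)_+ \Vert =
\tfrac{1}{2} \big( \Vert \varphi \Vert + \Vert \psi \Vert -
\Vert \varphi - \psi \Vert \big) . $$
So (2) restates the Powers--St{\o}rmer inequality
$\Vert \xi_\varphi - \xi_\psi \Vert^2 \leq \Vert \varphi - \psi \Vert$,
which is in \cite[Lemma 2.10]{H1}.
\end{proof}

Finally we record how projections are averaged.

\begin{lemma} \label{av}
Let $N \subset M$ be von Neumann algebras with the same identity, and
let $P$ be a projection of $M$ onto $N$ with
$\Vert P \Vert \leq \lambda$. If $D$ is a unital copy of $M_n$ in $N$,
then there is a projection of $M$ onto $N$, of norm at most $\lambda$,
which is a $D$-bimodule map.
\end{lemma}

\begin{proof}
Take $x \mapsto \int\!\!\int u^* P(uxv) v^* \, du \, dv$, where both
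integrals are with respect to Haar measure on the unitary group of $D$.
\end{proof}

\section{Column inequalities for projections}

Throughout this section $N \subset M$ are von Neumann algebras with the
same identity, and $\tau$ is a normal tracial state on $N$. We do not
need $\tau$ to be faithful. Write $\Vert y \Vert_2 = \tau(y^*y)^{1/2}$,
and let $L^2(N)$ be the associated Hilbert space. Since
$\Vert y \Vert_2$ is the supremum of $|\tau(w^*y)|$ over $w \in N$ with
$\Vert w \Vert_2 \leq 1$, this seminorm is weak* lower semicontinuous.

We say that $y \in N$ is a {\em multiplier} of a linear map
$P : M \rightarrow N$ if $P(ya) = yP(a)$ and $P(ay) = P(a)y$ for all
$a \in M$. Our first step turns multipliers into inequalities.

\begin{lemma} \label{col}
Let $P : M \rightarrow N$ be linear, with $\Vert P \Vert \leq \lambda$.
Suppose that the multipliers of $P$ include matrix units
$(e_{ij})_{i,j=1}^n$ with $\sum_i e_{ii} = 1$. Then there are positive
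functionals $\varphi, \psi$ on $M$, of norm at most $1$, such that for
all $a \in M$,
\begin{align*}
\Vert P(a) \Vert_2^2 & \leq \lambda^2
\big( \varphi(a^*a) + \tfrac{1}{n} \Vert a \Vert^2 \big) , \\
\Vert P(a) \Vert_2^2 & \leq \lambda^2
\big( \psi(aa^*) + \tfrac{1}{n} \Vert a \Vert^2 \big) .
\end{align*}
\end{lemma}

\begin{proof}
Since $\tau(e_{11}) = 1/n$, the element $\sqrt{n} \, e_{11}$ is a unit
vector in $L^2(N)$. Hence
$$ S(x) = \sqrt{n} \, P(x) e_{11} $$
defines a map $S : M \rightarrow L^2(N)$ of norm at most $\lambda$. Let
$f, g$ be states given by Lemma \ref{gro}. For $a \in M$ we have
$S(ae_{k1}) = \sqrt{n} \, P(a) e_{k1}$, and so
$$ n \, \tau \big( P(a) e_{kk} P(a)^* \big) \leq \lambda^2
\big( f(e_{1k} a^*a e_{k1}) + g(a e_{kk} a^*) \big) . $$
Summing over $k$ and dividing by $n$ gives
$$ \Vert P(a) \Vert_2^2 \leq \lambda^2
\Big( \frac{1}{n} \sum_{k=1}^n f(e_{1k} a^*a e_{k1}) +
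\frac{1}{n} \, g(aa^*) \Big) . $$
The functional $\varphi(x) = \frac{1}{n} \sum_k f(e_{1k} x e_{k1})$ is
positive, and $\varphi(1) = f(e_{11}) \leq 1$. This proves the first
inequality. For the second, apply the first to the map
$a \mapsto P(a^*)^*$, and use $\Vert y^* \Vert_2 = \Vert y \Vert_2$.
\end{proof}

Next we pass to the limit. The copies of $M_n$ which are used need not
be related to each other in any way.

\begin{proposition} \label{lim}
Suppose that $N$ is of type {\rm II}$_1$, and that there is a projection
of $M$ onto $N$ of norm at most $\lambda$. Then there are a bounded
projection $Q$ of $M$ onto $N$, and positive functionals $\varphi, \psi$
on $M$, such that
\begin{equation} \label{rc}
\Vert Q(a) \Vert_2^2 \leq \lambda^2 \varphi(a^*a)
\quad \text{and} \quad
\Vert Q(a) \Vert_2^2 \leq \lambda^2 \psi(aa^*), \qquad a \in M .
\end{equation}
\end{proposition}

\begin{proof}
For every $n$ the algebra $N$ contains a unital copy of $M_n$. Let $P_n$
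be the corresponding projection from Lemma \ref{av}, and let
$\varphi_n, \psi_n$ be the functionals given for $P_n$ by Lemma
\ref{col}. Take limits along a free ultrafilter. That is, let $Q(a)$ be
the weak* limit of $P_n(a)$ in $N$, and let $\varphi, \psi$ be the weak*
limits of $\varphi_n, \psi_n$ in $M^*$. Then $Q$ is a projection onto $N$
of norm at most $\lambda$. The inequalities follow from Lemma \ref{col}
and the lower semicontinuity of $\Vert \cdot \Vert_2$.
\end{proof}

The first half of (\ref{rc}) is the column inequality mentioned in the
introduction. Indeed it gives
$\sum_i \Vert Q(a_i) \Vert_2^2 \leq \lambda^2 \Vert \sum_i a_i^* a_i \Vert$
for columns of any length. The third step recovers a module map from
(\ref{rc}).

\begin{proposition} \label{back}
Suppose that $Q$ is a bounded projection of $M$ onto $N$ which satisfies
{\rm (\ref{rc})}. Then there are a nonzero central projection $z \in N$
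and a conditional expectation of $zMz$ onto $zN$.
\end{proposition}

\begin{proof}
We regard $N^{**}$ as a subalgebra of $M^{**}$, and $\varphi, \psi$ as
normal functionals on $M^{**}$. Let $\tilde{Q} : M^{**} \rightarrow N$ be
the weak*-continuous extension of $Q$. By Kaplansky's density theorem,
each element of $M^{**}$ is the strong* limit of a bounded net in $M$.
Using lower semicontinuity again, we see that (\ref{rc}) holds for
$\tilde{Q}$ and all $a \in M^{**}$.

The restriction of $\tilde{Q}$ to $N^{**}$ is the homomorphism $\kappa$
of \S 1. Let $r \in N^{**}$ be the central projection described there.
Thus $r$ commutes with $N$, and $\tilde{Q}(ry) = y$ for $y \in N$.

Let $u \in N$ be unitary, and let $e \leq r$ be a projection in $M^{**}$.
Then
$$ u = \tilde{Q}(eu) + \tilde{Q}((r-e)u) . $$
Apply the column inequality to the first term, and the row inequality to
the second. Since $\Vert u \Vert_2 = 1$, we obtain
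$1 \leq \lambda \varphi(u^*eu)^{1/2} + \lambda \psi(r-e)^{1/2}$, and
therefore
\begin{equation} \label{ov}
\varphi(u^*eu) + \psi(r-e) \geq \frac{1}{2\lambda^2} .
\end{equation}

Put $\varphi_0 = \varphi(r \cdot r)$ and $\psi_0 = \psi(r \cdot r)$. Let
$\xi$ and $\eta$ be the vectors which represent $\varphi_0$ and $\psi_0$
in the natural cone of a standard form of $M^{**}$. Then $r\xi = \xi$.
Given $u$, take $e$ to be the support of
$(\psi_0 - \varphi_0(u^* \cdot u))_+$. We have $e \leq r$, and the left
side of (\ref{ov}) equals $\varphi_0(u^*eu) + \psi_0(1-e)$. So Lemma
\ref{ps} gives
$$ \langle uJuJ \xi , \eta \rangle \geq \frac{1}{2\lambda^2}
\qquad \text{for every unitary } u \in N . $$

Let $\zeta$ be the vector of least norm in the closed convex hull of the
vectors $uJuJ\xi$. By the last inequality, $\zeta \neq 0$. By uniqueness,
$\zeta$ is fixed by every $uJuJ$. Since $r$ commutes with these
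operators, $r\zeta = \zeta$. Define
$\omega(x) = \langle x\zeta , \zeta \rangle$ for $x \in M$. This is a
nonzero positive functional, and $\omega(u^*xu) = \omega(x)$ for all
unitaries $u \in N$. It follows that
$$ \omega(xy) = \omega(yx), \qquad x \in M, \; y \in N . $$
For $y \in N$ we have $\omega(y) = \langle ry\zeta , \zeta \rangle$, and
the map $y \mapsto ry$ is normal. Thus the restriction of $\omega$ to $N$
is a nonzero normal trace. Let $z$ be its support, which is central in
$N$.

If $x \in zMz$ and $y \in zN$ are positive, then
$$ 0 \leq \omega(xy) = \omega(y^{1/2} x y^{1/2}) \leq
\Vert x \Vert \, \omega(y) . $$
By the Radon--Nikodym theorem for traces, there is a unique positive
$E(x) \in zN$ with $\omega(xy) = \omega(E(x)y)$ for all $y \in zN$. By
uniqueness, $E$ extends to a positive linear map $zMz \rightarrow zN$
which fixes $zN$. Being positive and unital, $E$ has norm $1$. It is
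therefore a conditional expectation.
\end{proof}

\section{A characterization of injective von Neumann algebras}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that $N \subset M$ are von Neumann algebras with the same
identity, and that $P$ is a projection of $M$ onto $N$ of norm $\lambda$.
Call a central projection $z \in N$ {\em good} if there is a contractive
projection of $zMz$ onto $zN$. Suppose that $(z_j)$ is an orthogonal
family of good projections, with associated maps $E_j$. Then the formula
$x \mapsto \sum_j E_j(z_j x z_j)$ shows that $\sum_j z_j$ is good. By
Zorn's lemma it is enough to prove that every nonzero central projection
of $N$ dominates a nonzero good one.

For any central $z$, the map $x \mapsto zP(x)$ is a bounded projection of
$zMz$ onto $zN$. So we may assume that $N$ is of type I, or of type
II$_1$, or properly infinite, and we need only find one nonzero good
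projection. Algebras of type I are injective, so in the first case $1$ is
good. In the second case $N$ has a normal tracial state, and Propositions
\ref{lim} and \ref{back} apply.

The properly infinite case is known (see \cite{CS1}), and we recall the
argument. For each $n$ choose isometries $v_1, \dots, v_n \in N$ with
$\sum_i v_i v_i^* = 1$. Let $P_n$ be given by Lemma \ref{av} for the span
of the matrix units $v_i v_j^*$, and put
$Q_n(x) = v_1^* P_n(v_1 x v_1^*) v_1$. This is a projection of $M$ onto
$N$, and
$$ P_n \Big( \sum_{i,j} v_i x_{ij} v_j^* \Big) =
\sum_{i,j} v_i Q_n(x_{ij}) v_j^* , \qquad [x_{ij}] \in M_n(M) . $$
Hence $\Vert Q_n^{(k)} \Vert \leq \lambda$ for $k \leq n$. A pointwise
weak* limit of $(Q_n)$ along a free ultrafilter is then a completely
bounded projection onto $N$. By Theorem \ref{cb}, $1$ is good.

Now let $N \subset B$ be as in the statement, with a bounded projection
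$P$. Then $N^{**}$ is a weak*-closed $*$-subalgebra of $B^{**}$, with
identity $q$ say. The map $P^{**}$ restricts to a bounded projection of
$qB^{**}q$ onto $N^{**}$. By the above there is a contractive projection
$E$ of $qB^{**}q$ onto $N^{**}$. Finally, $b \mapsto \kappa(E(qbq))$ is a
contractive projection of $B$ onto $N$, which is a conditional
expectation by Tomiyama's theorem.
\end{proof}

Even linearity of the projection can be dispensed with.

\begin{corollary} \label{inj}
For a von Neumann algebra $N \subset B(H)$, the following are equivalent:
\begin{itemize}
\item [(i)] $N$ is injective;
\item [(ii)] $N$ is a complemented subspace of $B(H)$;
\item [(iii)] there is a Lipschitz retraction of $B(H)$ onto $N$.
\end{itemize}
\end{corollary}

\begin{proof}
Only the implication from (iii) to (ii) remains to be shown. A theorem of
Lindenstrauss \cite{Li} says that if a subspace of a real Banach space is
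a dual space and a Lipschitz retract, then it is complemented. This gives
a bounded real linear projection $P$ onto $N$. The map
$x \mapsto \frac{1}{2}(P(x) - iP(ix))$ is a complex linear one.
\end{proof}

In particular, the von Neumann algebra of a discrete group $G$ is
complemented in $B(\ell^2(G))$ if and only if $G$ is amenable.

We saw in \S 1 that Theorem \ref{main} fails for subalgebras without a
predual. The correct statement for these involves the second dual.

\begin{corollary} \label{wep}
Let $A$ be a $C^*$-subalgebra of a $C^*$-algebra $B$. If the inclusion
$A \rightarrow A^{**}$ extends to a bounded linear map
$B \rightarrow A^{**}$, then it extends to a completely positive
contraction $B \rightarrow A^{**}$. In particular, a $C^*$-algebra which
is a complemented subspace of $B(H)$ has the weak expectation property.
\end{corollary}

\begin{proof}
The weak*-continuous extension of the given map is a bounded projection
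of $B^{**}$ onto $A^{**}$. Apply Theorem \ref{main}, and restrict the
resulting expectation to $B$.
\end{proof}

We end the section with ternary rings of operators, or TRO's, that is,
closed subspaces $Z \subset B(K,H)$ with $ZZ^*Z \subset Z$. The
weak*-closed injective TRO's are the corners of injective von Neumann
algebras \cite{EOR,B}. They too have a Banach space description.

\begin{corollary} \label{tro}
A weak*-closed TRO $Z \subset B(K,H)$ is an injective operator space if
and only if it is a complemented subspace of $B(K,H)$.
\end{corollary}

\begin{proof}
One direction is clear. For the other, let $P$ be a bounded projection
onto $Z$. After cutting down $H$ and $K$, we may suppose that $Z$ and
$Z^*$ act nondegenerately. Then $Z$ is the 1-2-corner of the von Neumann
algebra $L$ which it generates on $H \oplus K$.

Let $v$ be an extreme point of the unit ball of $Z$. This is a partial
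isometry with $(1-vv^*)Z(1-v^*v) = 0$. Put $q = v^*v$. The map
$x \mapsto v^*P(vx)q$ is a bounded projection of $qB(K)q$ onto
$v^*Zq = qLq$. So $qLq$ is injective by Theorem \ref{main}. If $c$ is a
central projection of $L$ with $cq = 0$, then $cv = 0$. Hence
$cZ = c(1-vv^*)Z(1-q) = 0$, and $c = 0$. Thus $q$ has central support
$1$, and $L'$ is isomorphic to the commutant of $qLq$ on $qK$. Since
injectivity passes to commutants, $L$ is injective. So is its corner $Z$.
\end{proof}

\section{$C^*$-algebras which are close to dual spaces}

We now prove Theorem \ref{sak}. Let $A$ be a $C^*$-algebra. We let
$A^{**}$ act on the space $H$ of the universal representation, and write
$A^1 = A + \Co 1$. We shall single out a subalgebra of $A^{**}$ whose
elements locally multiply like elements of $A$. It is a relative of the
local multiplier algebra of \cite{AM}, but we need nothing from that
theory.

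Write $r(y)$ for the range projection of $y$, and let
$\Op = \{ r(y) : y \in A, \; y \neq 0 \}$. Every member of $\Op$ is
$r(b)$ for a positive $b \in A$ of norm $1$. The set $\Op$ is invariant
under conjugation by unitaries of $A^1$.

\begin{lemma} \label{loc}
Let $c \in A$ be selfadjoint, let $e \in \Op$, and let $\gamma$ be real.
If $\langle cv,v \rangle > \gamma$ for some unit vector $v \in eH$, then
there is $e' \leq e$ in $\Op$ with $e'ce' \geq \gamma e'$.
\end{lemma}

\begin{proof}
Write $e = r(b)$ with $b \geq 0$, and put $d = b(c-\gamma)b$. Since $bH$
is dense in $eH$, we have $d_+ \neq 0$. If $y = bd_+$, then
$y^*(c-\gamma)y = d_+^3$, which is positive and nonzero. Take
$e' = r(y)$.
\end{proof}

Let $\Lo$ be the set of $\xi \in A^{**}$ with the following property:
for every $\eps > 0$ and $e \in \Op$, there are $e' \leq e$ in $\Op$ and
$a \in A$ with
$$ \Vert (\xi - a) e' \Vert < \eps . $$
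Let $\Lo_0$ be the set of those $\xi$ for which we may always take
$a = 0$. Put
$$ \Bo = \{ \xi \in \Lo : \xi^* \in \Lo \}, \qquad
I = \Bo \cap \Lo_0 . $$

\begin{lemma} \label{alg}
\begin{itemize}
\item [(1)] $\Bo$ is a $C^*$-algebra containing $A$, and $I$ is a closed
ideal of $\Bo$ with $A \cap I = (0)$. Thus $A$ embeds isometrically in
$\Bo/I$.
\item [(2)] $\Bo$ contains the supremum in $A^{**}$ of every bounded
increasing net of selfadjoint elements of $A$.
\item [(3)] If $c \in \Bo$ and $\Vert c + I \Vert > \gamma > 0$, then
there is $e \in \Op$ with $\Vert cv \Vert \geq \gamma \Vert v \Vert$ for
all $v \in eH$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) The defining inequality persists when $e'$ is made smaller. It
follows that $\Lo$ and $\Lo_0$ are norm closed subspaces. For a unitary
$x \in A^1$ we have $(\xi x - ax)e = (\xi - a)(xex^*)x$. Hence both
spaces are invariant under right multiplication by $x$, and so by all of
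$A^1$.

If $\xi, \xi' \in \Lo$, we can first shrink $e$ so that $\xi\xi'e$ is
close to $\xi a'e$ for some $a' \in A$, and then use the fact that
$\xi a' \in \Lo$. Thus $\Lo$ is an algebra. The same argument shows that
$\Lo_0$ is a right ideal in $\Lo$, and it is clearly a left ideal.

If $a \in A$ is nonzero, then Lemma \ref{loc} gives $e \in \Op$ with
$ea^*ae \geq \frac{1}{4}\Vert a \Vert^2 e$. So $a \notin \Lo_0$.

(2) We may suppose that $0 \leq a_\alpha \uparrow \xi$. Given $e$ and
$\eps$, put $\beta = \Vert e \xi e \Vert$. There are an index $\alpha$
and a unit vector $v \in eH$ with
$\langle a_\alpha v,v \rangle > \beta - \eps$. By Lemma \ref{loc} there
is $e' \leq e$ in $\Op$ with $e'a_\alpha e' \geq (\beta - \eps)e'$. Then
$0 \leq e'(\xi - a_\alpha)e' \leq \eps e'$, and so
$\Vert (\xi - a_\alpha)e' \Vert^2 \leq \eps \Vert \xi \Vert$.

(3) Choose $\gamma_1$ with $\gamma < \gamma_1 < \Vert c + I \Vert$. Then
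$k = (|c| - \gamma_1)_+$ lies in $\Bo$ but not in $I$. So there are
$\delta > 0$ and $e_0 \in \Op$ such that $\Vert ke \Vert \geq 2\delta$
for all $e \leq e_0$ in $\Op$. Let $0 < \eps < \delta$, and choose
$e_1 \leq e_0$ in $\Op$ and $a \in A$ with
$\Vert (k-a)e_1 \Vert < \eps$. Then $\Vert ae_1 \Vert > \delta$. By Lemma
\ref{loc} there is a nonzero $b \in A$, with $r(b) \leq e_1$, such that
$\Vert aw \Vert \geq \delta \Vert w \Vert$ for $w \in bH$.

For such $w$, the vector $v = aw$ satisfies
$\Vert v - kw \Vert \leq (\eps/\delta) \Vert v \Vert$. Also
$\Vert ckw \Vert \geq \gamma_1 \Vert kw \Vert$. Hence
$$ \Vert cv \Vert \geq
\big( \gamma_1 (1 - \eps/\delta) - \Vert c \Vert \eps/\delta \big)
\Vert v \Vert . $$
If $\eps$ is small enough, then $e = r(ab)$ has the required property.
\end{proof}

The next estimate is the source of the constant $2$. It is a
noncommutative form of the peaking argument of \cite{Am,IS}.

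\begin{proposition} \label{key}
Let $P$ be a projection of $A^{**}$ onto $A$ with
$\Vert P \Vert \leq \lambda$. Then
$$ \Vert (P\xi - \xi) + I \Vert \leq (\lambda - 1) \Vert \xi \Vert ,
\qquad \xi \in \Bo . $$
\end{proposition}

\begin{proof}
Let $\Vert \xi \Vert \leq 1$, put $c = P\xi - \xi$, and suppose that
$\Vert c + I \Vert > \gamma > 0$. We must show that
$\lambda \geq 1 + \gamma$. The idea is to alter $\xi$, essentially by an
element of $A$, so that it peaks in the same direction as $c$.

Fix $0 < \eps < \min \{ \gamma, 1/8 \}$. Take $e$ as in Lemma \ref{alg}
(3), and shrink it so that $\Vert (\xi - a_1)e \Vert < \eps$ for some
$a_1 \in A$. Put $a_0 = P\xi - a_1 \in A$. Then
$\Vert (c - a_0)e \Vert < \eps$, so that
$\beta = \Vert a_0 e \Vert > \gamma - \eps$. Choose a positive
contraction $b \in A$ with $r(b) = e$ and
$\Vert a_0 b \Vert > (1-\eps)\beta$; a high root of any positive
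contraction with range projection $e$ will do.

Let $y = a_0 b$ have polar decomposition $y = s|y|$, and note that
$s^*s \leq e$. Let $e_1 \in \Op$ be the spectral projection of $|y^*|$
for $((1-\eps)\beta, \infty)$. Since $\xi^* \in \Lo$, there are
$e_2 \leq e_1$ in $\Op$ and $a_2 \in A$ with
$\Vert e_2(\xi - a_2) \Vert < \eps$. By the functional calculus there are
positive $g, g_1 \in e_2 A^{**} e_2 \cap A$ of norm $1$ with
$gg_1 = g_1$. Choose a unit vector $u \in H$ with $g_1 u = u$, and put
$$ w = g_1 s, \qquad f = s^* g s, \qquad v = s^* u . $$
The elements $w$ and $f$ lie in $A$. Indeed they are unchanged if $s$ is
replaced by $s\theta(|y|) \in A$, where $\theta$ is continuous, vanishes
near $0$, and equals $1$ on $[(1-\eps)\beta, \infty)$. Moreover $v$ is a
unit vector in $eH$, and
$$ f = ef, \qquad gw = w = wf, \qquad fv = v, \qquad wv = u . $$

Define $\xi' = (1-g)\xi(1-f) + w$. The two summands are contractions with
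orthogonal ranges and orthogonal initial spaces, so
$\Vert \xi' \Vert \leq 1$. Also $\xi' v = u$. The difference
$\xi' - \xi = w - g\xi(1-f) - \xi f$ is within $2\eps$ of the element
$w - ga_2(1-f) - a_1 f$ of $A$. Since $P - {\rm Id}$ vanishes on $A$, we
get
\begin{equation} \label{pert}
\Vert P\xi' - \xi' - c \Vert \leq 2(\lambda + 1)\eps .
\end{equation}

It remains to estimate $\langle cv,u \rangle$. The vector $v$ lies in the
spectral subspace of $|y|$ for $((1-\eps)\beta, \infty)$. Therefore
$$ (1-\eps)\beta \leq \langle |y|v,v \rangle = \langle yv,u \rangle
\leq \beta \Vert bv \Vert . $$
It follows that
$\Vert v - bv \Vert^2 \leq 1 - \Vert bv \Vert^2 \leq 2\eps$. As
$v - bv \in eH$, we obtain
$$ {\rm Re} \, \langle cv,u \rangle \geq
{\rm Re} \, \langle a_0 v,u \rangle - \eps \geq
(1 - \eps - \sqrt{2\eps})(\gamma - \eps) - \eps . $$
By (\ref{pert}),
$$ \lambda \geq {\rm Re} \, \langle (P\xi') v,u \rangle \geq
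1 + {\rm Re} \, \langle cv,u \rangle - 2(\lambda+1)\eps . $$
Letting $\eps \rightarrow 0$ gives $\lambda \geq 1 + \gamma$.
\end{proof}

\begin{corollary} \label{mon}
If there is a projection of $A^{**}$ onto $A$ of norm less than $2$, then
$\Bo = A + I$.
\end{corollary}

\begin{proof}
By Proposition \ref{key}, every $x \in \Bo/I$ has distance at most
$(\lambda - 1)\Vert x \Vert$ from the closed subspace $A$. Since
$\lambda - 1 < 1$, Riesz's lemma shows that this subspace is all of
$\Bo/I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sak}]
Let $\lambda = \Vert T \Vert \Vert T^{-1} \Vert < 2$, and let
$\tilde{T} : A^{**} \rightarrow Y^*$ be the weak*-continuous extension of
$T$. Then $P = T^{-1}\tilde{T}$ is a projection of $A^{**}$ onto $A$ of
norm at most $\lambda$.

Since $I$ is an $A$-bimodule, its weak* closure is a two-sided ideal of
$A^{**}$. Write this ideal as $(1-z)A^{**}$, where $z$ is a central
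projection. Let $(h_\alpha)$ be an approximate identity for $I$
consisting of positive contractions. Then $h_\alpha \rightarrow 1-z$
weak*.

Fix $a \in A$, and apply Proposition \ref{key} to
$\xi = a(2h_\alpha - 1) \in \Bo$. Here
$\Vert \xi \Vert \leq \Vert a \Vert$, and
$P\xi - \xi = 2P(ah_\alpha) - 2ah_\alpha$, with $ah_\alpha \in I$. Since
$A$ embeds isometrically in $\Bo/I$, we obtain
$2 \Vert P(ah_\alpha) \Vert \leq (\lambda - 1)\Vert a \Vert$. Thus
$$ \Vert \tilde{T}(ah_\alpha) \Vert \leq
\tfrac{1}{2} (\lambda - 1) \Vert T \Vert \Vert a \Vert . $$
This inequality passes to the weak* limit in $Y^*$. Applying $T^{-1}$, we
conclude that
$$ \Vert a - P(za) \Vert = \Vert P(a(1-z)) \Vert \leq
\tfrac{1}{2} \lambda (\lambda - 1) \Vert a \Vert . $$
As $\lambda(\lambda-1) < 2$, the map $a \mapsto P(za)$ is invertible on
$A$. In particular the $*$-homomorphism $a \mapsto za$ is one-to-one.

A bounded increasing net in $zA$ is therefore of the form $(za_\alpha)$,
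where $(a_\alpha)$ is bounded and increasing in $A$. By Lemma \ref{alg}
(2) and Corollary \ref{mon}, the supremum $\xi$ of $(a_\alpha)$ in
$A^{**}$ lies in $A + I$. So the supremum $z\xi$ of $(za_\alpha)$ lies in
$zA$. Kadison proved that a $C^*$-algebra of operators which contains the
strong limits of its bounded increasing nets is weakly closed (\cite{Ka};
see also \cite[Theorem 2.4.4]{Pe}). Hence $zA = zA^{**}$, and $A$ is
$*$-isomorphic to this von Neumann algebra.

Since $\tilde{T}(za) = TP(za)$, the restriction of $\tilde{T}$ to
$zA^{**}$ is a weak*-continuous isomorphism onto $Y^*$. It is thus the
adjoint of an isomorphism of $Y$ onto the predual of $zA^{**}$.

For the last assertion, let $\mathcal{U}$ be a free ultrafilter on the
natural numbers, and let
$A = \{ x \in \ell^\infty : \lim_{\mathcal{U}} x_n = 0 \}$. The space
$\ell^\infty / \Co 1$ is the dual of
$Y = \{ y \in \ell^1 : \sum_n y_n = 0 \}$. The quotient map restricts to
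a contraction $T : A \rightarrow Y^*$. Its inverse is
$x + \Co 1 \mapsto x - (\lim_{\mathcal{U}} x_n) 1$, which has norm at
most $2$. But $A$ has no identity, so it is not a von Neumann algebra. By
the first part, $\Vert T \Vert \Vert T^{-1} \Vert$ is exactly $2$.
\end{proof}

We note finally that Corollary \ref{mon} does not use a predual. Together
with Lemma \ref{alg}, it shows that a $C^*$-algebra which is the range of
a projection of norm less than $2$ on its second dual is monotone
complete. Indeed, suppose that $a_\alpha \uparrow \xi$ in $A^{**}$, and
write $\xi = a + \eta$ with $a \in A$ and $\eta \in I$. Passing to
$\Bo/I$, we see that $a$ is the least upper bound of $(a_\alpha)$ in $A$.
For commutative $A$ this recovers the result of \cite{Am,IS} quoted in
\S 1.

\end{document}
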